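\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Ques}{Question}
\newtheorem*{Conj}{Conjecture}

\newcommand{\z}{\mathbb{Z}}
\newcommand{\re}{\mathbb{R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Chip-Firing Games and Special Divisors]{Chip-Firing Games and Special Divisors: \\
Brill--Noether Existence for Graphs up to a Polylogarithmic Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\begin{abstract}
Let $G$ be a connected graph of genus $g$ with $n$ edges. By analogy with algebraic curves, Baker conjectured that $G$ has a divisor of degree $d$ and rank at least $r$ whenever $(r+1)(g-d+r)\le g$. We prove this, for all graphs and all ranks, with $g$ replaced by $g/(C\log^C n)$, where $C$ is an absolute constant. In particular every graph has a divisor of degree $g-1$ whose rank is at least of order $\sqrt g$, up to a power of $\log n$. The proof does not use algebraic geometry. It treats the chip-firing game as a nonlinear electrical network.
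\end{abstract}

\section{Introduction}

The critical group of a graph, defined through a chip-firing game \cite{Biggs}, has much in common with the Jacobian of a curve. Musiker \cite{Mus} found a precise instance: up to signs, the critical groups of the $(q,t)$-wheel graphs are counted by the polynomials that count points on an elliptic curve, and rotating the wheel imitates the Frobenius map. He asked which other Jacobians are mirrored by critical groups. Behind this lies the broader problem of deciding how much of the geometry of a Jacobian survives in the critical group of an arbitrary graph.

Baker and Norine \cite{BN} showed that the Riemann--Roch theorem survives. The next question concerns special divisors, and Baker \cite[Conjecture 3.9(1)]{Bak} predicted the same answer as for curves. Throughout, graphs are finite, connected and loopless, multiple edges are allowed, and the genus is the first Betti number.

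\begin{Conj}[Baker]
If $r,d\ge 0$ and $(r+1)(g-d+r)\le g$, then every graph of genus $g$ has a divisor of degree $d$ and rank at least $r$.
\end{Conj}

Baker deduced from the theorem for curves that such a divisor exists after subdividing the edges, and Christ and Ma \cite{CM} bounded the subdivision needed by the degree of the Brill--Noether locus. For the graph itself the conjecture is open; see \cite{BJ} for the gap in a proposed algebraic proof. It is known for $g\le5$ \cite{AR}, in degree $g-1$ for sufficiently dense graphs \cite{Man1}, and for several special families. The closest work to ours is that of Manjunath \cite{Man2}, who studied the conjecture up to a multiplicative factor. He proved it up to a constant, in degrees near $g-1$, for regular expanders of even valence and for almost-Ramanujan and random regular graphs of fixed valence at least five.

Our theorem places no hypothesis on the graph or on the rank. Let $g\ge2$ and contract all bridges of $G$. A \emph{thread} is a maximal path, possibly closed, whose interior vertices have degree two. Let $a(G)$ be the ratio of the lengths of a longest and a shortest thread, and put
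$$\lambda=\log_2\big(2g\,a(G)\big).$$
If $G$ has $n$ edges then $\lambda\le 2\log_2 n+1$.

\begin{Thm}\label{main}
There is an absolute constant $C$ with the following property. If $G$ is a graph of genus $g\ge2$, and $r\ge0$ and $d$ are integers with
$$(r+1)(g-d+r)\le \frac{g}{C\lambda^{C}},$$
then $G$ has a divisor of degree $d$ and rank at least $r$.
\end{Thm}

\begin{Cor}\label{half}
There are absolute constants $c,C>0$ such that every graph of genus $g\ge 2$ with $n$ edges has a divisor of degree $g-1$ and rank at least $c\sqrt g/(\log n)^{C}-1$.
\end{Cor}

Chains of loops with $O(g^2)$ edges have no divisor of degree $d$ and rank $r$ when $(r+1)(g-d+r)>g$ \cite{CDPR}. Both statements are therefore optimal apart from the logarithms. We do not prove the conjecture itself, and Theorem \ref{main} loses its force if the thread lengths range over more than $g^{c}$ powers of two.

The paper is arranged as follows. In Section 2 we show that a divisor of small rank is witnessed by a potential whose flow has few sources. The divisors we use come from orientations, in the spirit of \cite{BN, ABKS}, and Section 3 constructs a well balanced orientation to start from. In Section 4 we move chips along some of its cycles to build a trap, which forces a source on any potential that oscillates little nearby (Theorem \ref{trap}). Section 5 finds many regions of small oscillation (Theorem \ref{regions}). Building one trap changes the flows through all the others, and in Section 6 we deal with this by placing the traps at random and removing them one at a time. Section 7 poses some questions.

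Several standard tools are borrowed: expander decompositions \cite{KVV}, region growing \cite{LR}, exponential random shifts \cite{MPX}, the obstacle problem for divisible sandpiles \cite{LP}, and the Caccioppoli inequality of elliptic regularity theory. We prove what we need of them, except for one lemma of \cite{MPX}.

\section{Chip-Firing as a Flow Problem}

A \emph{divisor} is an integer number of chips on each vertex, and its degree is the total. Two divisors are equivalent if they differ by $\Delta h$ for an integer function $h$, where $\Delta h(v)=\sum_{vw}(h(w)-h(v))$. The rank of $D$ is at least $r$ if $D-Z$ is equivalent to an effective divisor for every effective $Z$ of degree $r$. Besides Riemann--Roch, we use \cite[Theorem 3.3]{BN}: if $D$ is not equivalent to an effective divisor, then $D\le\nu+\Delta h$ for some $h$ and some linear order on the vertices, where $\nu(v)+1$ counts the edges joining $v$ to earlier vertices.

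Put $k=r+1$ and $s=g-d+r$. If $s\le0$, every divisor of degree $d$ has rank at least $r$. Passing to the residual divisor exchanges $k$ and $s$, so we assume $1\le k\le s$. The ends of a bridge are equivalent, so we also assume that $G$ has no bridges.

We write $A\lesssim B$ if $A\le c\lambda^cB$ for an absolute constant $c$. Let $b=\lceil c_0\lambda^{c_0}\rceil$, where the absolute constant $c_0$ is large enough for the estimates below. No implied constant depends on $c_0$. It suffices to prove Theorem \ref{main} when
\begin{equation}\label{hyp}
g\ge b^8ks.
\end{equation}

Let $V$ consist of the vertices of degree at least three and a middle vertex of each closed thread. They divide $G$ into paths, which we regard as the edges of a loopless bridgeless graph $\Gamma=(V,E)$, with integer lengths $\ell_e$. We have $|V|\le 3g$, $|E|\le4g$ and $\ell_{\max}\le3a(G)\ell_{\min}$. For $W\subseteq V$, let $\partial W$ be the set of edges with exactly one end in $W$, and let $\vol W$ be the sum of the degrees in $W$.

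Suppose each edge is oriented, from its tail $e^-$ to its head $e^+$. For $u:V\to\re$ put $du(e)=u(e^-)-u(e^+)$, and call $e$ \emph{downhill} if $du(e)>0$. For $z:E\to\re$ let $\dv z(v)$ be the outflow minus the inflow at $v$, so that $\sum_e z\,du=\sum_v u\dv z$. Call $u$ \emph{generic} if no two of its values differ by an integer.

A \emph{setting} is a choice of integers $0\le t_e\le\ell_e$. Let $p_e$ be the vertex of $G$ on the path $e$ at distance $t_e$ from its tail, and define
$$D_t=\sum_{e\in E}p_e-\sum_{v\in V}v,\qquad z^t(u)_e=\Big\lceil \frac{du(e)-t_e}{\ell_e}\Big\rceil .$$
Fix $v_0\in V$ and put $P=(s-k)v_0$. Then $D_t-P$ has degree $d$. A \emph{witness} for $t$ is a generic $u$ with
$$\sum_{v\in V}\big(\dv z^t(u)-P\big)_+(v)<k.$$
Note that a witness has $\|\dv z^t(u)\|_1<2s$.

\begin{Lem}\label{wit}
If $D_t-P$ has rank less than $r$, then $t$ has a witness.
\end{Lem}

\begin{proof}
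There is an effective $Z$ of degree $k-1$ with $D_t-P-Z\le\nu+\Delta h$. Define $f$ on $V(G)$ by adding to $h$ distinct numbers in $(0,1)$ that decrease along the order. Then
$$(\nu+\Delta h)(v)=\sum_{vw}\lceil f(w)-f(v)\rceil-1.$$
Orient the edges of $G$ along the paths. On the $i$th edge of the path $e$, put $z_i=\lceil df\rceil-1$ if $i\le t_e$, and $z_i=\lceil df\rceil$ otherwise. Since $\lceil -df\rceil=1-\lceil df\rceil$, we get $D_t-\nu-\Delta h=\dv z$ on $G$. Hence $\sum(\dv z-P)_+<k$.

Let $u$ be the restriction of $f$ to $V$, and $\bar z$ the mean of the $z_i$ on $e$. Summing along $e$ gives $\bar z-1<(du(e)-t_e)/\ell_e<\bar z$. So $z^*=z^t(u)_e$ lies between the least and the greatest $z_i$. Replace every $z_i$ by $z^*$. This adds at most $(z^*-z_1)_++(z_{\ell_e}-z^*)_+$ to the sum at the ends of $e$, and removes $\sum_i(z_{i+1}-z_i)_+$ from the interior, which is at least as much.
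\end{proof}

Our goal is thus a setting with no witness. Call a pair $(u,z)$ \emph{passive} if $z\,du\ge0$ and $|z-du/\ell|\le1$ on every edge. The pairs $(u,z^t(u))$ are passive. For any passive pair, and any set $W$ of the form $\{u>c\}$ or $\{u\ge c\}$,
\begin{equation}\label{flux}
\sum_{e\in\partial W}|z_e|=\sum_{v\in W}\dv z(v)\le\tfrac12\|\dv z\|_1 .
\end{equation}

\section{A Balanced Orientation}

When $t_e=0$, a downhill edge carries at least one unit of flow, while an uphill edge may carry none. To make (\ref{flux}) bound the sizes of cuts, we need an orientation in which cuts are balanced, even inside small parts of the graph. Edges arranged in series require separate treatment.

\begin{Prop}\label{orient}
There are an orientation of $\Gamma$, a family $\mathcal C$ of edge-disjoint directed cycles, and a set of edges called \emph{links}, none on a cycle of $\mathcal C$, such that:
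\begin{enumerate}
\item[(a)] $|\mathcal C|\gtrsim g$.
\item[(b)] Every $f:V\to\re$ satisfies $\sum_e|df|\le72\sum_e(df)_+$.
\item[(c)] If $f$ has $N$ downhill edges, then the number of edges other than links with $df\ne0$ is $\lesssim b^2N+g/b$.
\item[(d)] If $t$ vanishes off the cycles of $\mathcal C$ and $u$ is a witness for $t$, then $z^t(u)$ vanishes on at most $2sb$ links.
\end{enumerate}
\end{Prop}

\begin{proof}
Starting from the trivial partition of $V$, split a part into $W$ and $W'$ whenever fewer than $\min(\vol W,\vol W')/b^2$ edges join them. A vertex is on the side of smaller volume $O(\log g)$ times, so in the end $\lesssim g/b^2$ edges join different parts. Delete the bridges inside each part and call the resulting components \emph{blocks}. A cut of a block extends to a cut of its part with the same edges, so blocks inherit the expansion property. Contracting the blocks gives a bridgeless graph of genus $\bar g\lesssim g/b^2$. It is a union of at most $3\bar g$ paths, possibly closed, whose interior vertices have degree two.

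On each such path mark as many disjoint \emph{strings} of $b$ consecutive interior blocks as possible. The links are the $b-1$ edges joining consecutive blocks in each string. At most $|V|/b+3b\bar g\lesssim g/b$ edges between blocks are not links. Every block of a string contains an edge, because the two edges at a vertex of degree two in $\Gamma$ are parallel. In each string, \emph{reserve} a block with the fewest edges.

The reserved blocks have at most $4g/b$ edges in all, so the other blocks have total genus at least $g/2$. They therefore contain a family $\mathcal C$ of at least $cg/\log g$ edge-disjoint cycles \cite{EP}. (After pruning and suppressing vertices of degree at most two, there is always a cycle with $O(\log g)$ edges, and deleting it lowers the genus by $O(\log g)$.) This gives (a).

By Seymour's theorem \cite{Sey}, a bridgeless graph has a circulation with values in $\{\pm1,\dots,\pm5\}$. Let $\phi_0$ be one on $\Gamma$, let $\phi_1$ be a sum of one on each block, and let $\phi_2$ be a sum of unit circulations on the cycles of $\mathcal C$. Orient $\Gamma$ so that $\phi=\phi_0+6\phi_1+36\phi_2$ is positive. The cycles of $\mathcal C$ become directed. Since $1\le\phi\le71$ and $\sum\phi\,df=0$, we get (b).

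On each block, $6\phi_1+36\phi_2$ is a circulation with values in $[6,66]$. So every cut of a block has at least a twelfth of its edges in each direction. Given $f$, take its median on a block, weighted by degree. The vertices above the median and those below it each form a set of at most half the volume. The edges of the block that leave the first set or enter the second are downhill. By expansion, these sets have total volume $O(b^2N)$ over all blocks, which gives (c).

For (d), at most $2s$ vertices have nonzero divergence. Consider a string containing none of them. Its reserved block has a directed cycle on which $t=0$, and one edge of this cycle is downhill and carries flow. Flow moves strictly from higher to lower values of $u$ and is conserved in the string. So it enters at one end of the string and leaves at the other, and every link of the string carries flow.
\end{proof}

Fix this orientation. Choose a base vertex on each cycle of $\mathcal C$, and let the \emph{mass} $\mu(W)$ be the number of cycles based in $W$. Thus $g\lesssim\mu(V)\le g$ and $\mu(v)\le\deg v$. By Lemma \ref{wit}, we may assume from now on that the setting $t=0$ has a witness.

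\section{Trapping a Source}

Let $H$ be a positive integer, called the scale. The \emph{capacity} of a function $\chi$ is
$$\cp_H(\chi)=\sum_e\big(|d\chi|+H|d\chi|^2/\ell_e\big).$$
A \emph{site} of scale $H$ is a pair $(\chi,B)$ with $\chi:V\to[0,1]$ and $B:V\to\z_{\ge0}$, where $B=0$ on $\supp\chi$. Its \emph{cost} and \emph{value} are
$$\mathrm{cost}=\cp_H(\chi)+\sum_e|d\chi|\,|dB|/\ell_e,\qquad
\mathrm{value}=\big(\mu\{\chi=1\}-68\,\mathrm{cost}\big)_+ .$$
We say that $u$ is \emph{controlled at} $x_0$ if, for some real $\rho$, we have $u(x_0)\ge\rho-9H$, and $u\le\rho+8H+B$ on $\supp\chi$ and its neighbors.

\begin{Thm}\label{trap}
For every site there are a family $\mathcal A\subseteq\mathcal C$ of cycles inside $\supp\chi$, with $|\mathcal A|\ge\mathrm{value}$, and integers $t_e\in[0,\ell_e]$ on their edges, with the following property. Extend $t$ to a setting that vanishes on all other edges meeting $\supp\chi$. If $u$ is generic and controlled at some vertex of a cycle of $\mathcal A$, then $\dv z^t(u)\ge1$ at some vertex of $\supp\chi$.
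\end{Thm}

\begin{proof}
Let $S=\supp\chi$ and $h=17H$, and put $\Psi_e(y)=\int_0^y\lceil x/\ell_e\rceil\,dx$. Consider the integer functions $F$ with $0\le F\le2h$ on $S$ and $F=-B$ off $S$. Writing $y_e=F(e^+)-F(e^-)$, set
$$\mathcal G(F)=\sum_e\Psi_e(y_e)-\sum_{C\in\mathcal C}\big(\min_CF-h\big)_+ .$$
Among the minimizers of $\mathcal G$, take one with the least sum. Let $\mathcal A$ consist of the cycles on which $F>h$, and call their edges \emph{active}.

\smallskip\noindent\emph{The size of $\mathcal A$.}
The function $\Psi_e$ is nonnegative, increases away from $0$, and is linear between consecutive integers, with $|\Psi_e'(y)|\le1+|y|/\ell_e$. In particular $\mathcal G(F)\ge\sum\Psi_e(dB)-h|\mathcal A|$. Compare $F$ with $F^*=-B+\lfloor2h\chi+\vartheta\rfloor$, where $\vartheta$ is uniform in $[0,1)$. For $F^*$ the expected contribution of $e$ is
$$\Psi_e(dB-2h\,d\chi)\le\Psi_e(dB)+2h|d\chi|\Big(1+\frac{|dB|+2h|d\chi|}{\ell_e}\Big).$$
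If $C$ is based where $\chi=1$, the expectation of $(\min_CF^*-h)_+$ is at least $h-2h\sum_{e\in C}|d\chi|$. Hence
$$\mathcal G(F)\le\sum\Psi_e(dB)+68h\cdot\mathrm{cost}-h\,\mu\{\chi=1\},$$
and $|\mathcal A|\ge\mathrm{value}$.

\smallskip\noindent\emph{The setting.}
Let each edge $e$ give $\lfloor(y_e-t_e)/\ell_e\rfloor+1$ to its tail and $-\lceil(y_e-t_e)/\ell_e\rceil$ to its head, and let $A(x)$ be the total given to $x$. We shall choose $t$ on the active edges so that
\begin{equation}\label{eff}
A(x)\ge1\quad\text{whenever }F(x)>0 .
\end{equation}
Call $e$ \emph{tight} if $\ell_e$ divides $y_e$. With $t_e=0$, an edge gives $1$ in total if it is tight and $0$ otherwise. On an active edge take $t_e\equiv y_e\pmod{\ell_e}$. If the edge is not tight, this gives one more unit to its head than $t_e=0$ would. If it is tight, the choice between $t_e=0$ and $t_e=\ell_e$ lets us move one unit from the tail to the head.

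By Hall's theorem, (\ref{eff}) can be achieved provided that, for every nonempty $W\subseteq\{F>0\}$, the largest possible value of $\sum_WA$ is at least $|W|$. This largest value is additive over the components of $W$ with respect to the edges that are tight or active. So we may assume that $W$ is connected by such edges.

Let $\gamma(W)$ be the amount that the edges of $\partial W$ give to $W$ when $t=0$. Let $N_1$ count the cycles of $\mathcal A$ contained in $W$, and $N_2$ the other cycles of $\mathcal A$ that meet $W$. Lowering $F$ by one on $W$ changes $\sum\Psi_e$ by exactly $\gamma(W)$, and it strictly increases the integer $\mathcal G$. Hence $\gamma(W)+N_1+N_2\ge1$. At least $|W|-1+N_1$ edges inside $W$ are tight or active, and each gives $1$. Each of the $N_2$ cycles has an edge entering $W$, which can give an extra unit. So $\sum_WA$ can be made at least $|W|-1+N_1+N_2+\gamma(W)\ge|W|$.

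\smallskip\noindent\emph{The source.}
Let $u$ be controlled at $x_0$, on a cycle of $\mathcal A$. Then $(u+F)(x_0)>\rho+8H$. On $S$ and its neighbors we have $u+F\le\rho+8H$ wherever $F\le0$. So the maximum of $u+F$ over this set is attained at a vertex $x$ with $F(x)>0$, and it is strict because $u$ is generic. Thus $du(e)>y_e$ on edges leaving $x$ and $du(e)<y_e$ on edges entering $x$. This gives $\dv z^t(u)(x)\ge A(x)\ge1$.
\end{proof}

\section{Regions of Small Oscillation}

We now look for sites at which all relevant potentials are controlled. As the setting has not been chosen yet, we allow a small set $X$ of edges to behave in any passive way.

A \emph{law} on an edge is a nondecreasing function $\zeta$. A pair $(u,z)$ \emph{obeys} it if $z$ lies between the left and right limits of $\zeta$ at $du$. We use the laws $\zeta_e(y)=\lceil y/\ell_e\rceil$, except that on a link the value $0$ is replaced by $-1/b$. The purpose of this change is that a link with $du\ne0$ now carries flow at least $1/b$ in absolute value.

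Let $X$ be a set of edges of cycles of $\mathcal C$. Define $\mathcal F(X)$ to be the set of passive pairs $(u,z)$ that obey $\zeta_e$ for all $e\notin X$ and satisfy
$$\|\dv z\|_1\le8s,\qquad |\dv z|\le P+3\deg/b .$$
By (\ref{flux}), any two values of such a $u$ differ by at most $15g^2\ell_{\max}$, and $\mathcal F(X)$ is compact modulo constants. We use the scales $H_i=2^{I-i}\ell_{\min}$ for $0\le i\le I$, where $I$ is least with $H_0\ge15g^2\ell_{\max}$. Thus $1\le I\lesssim1$.

A site of scale $H$ is \emph{valid for} $X$ if for every $(u,z)\in\mathcal F(X)$ there is $\rho$ with
$$u\le\rho+8H+B\ \text{ on }V,\qquad u\ge\rho-9H\ \text{ on }\supp\chi .$$
A site valid for $X$ is valid for every subset of $X$. Put $m=b^3s$.

\begin{Thm}\label{regions}
There are numbers $\kappa\lesssim1$ and $\alpha\gtrsim1$ such that, whenever $|X|\le g/b^3$, there exist a scale $H=H_i$ and two finite families:
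\begin{enumerate}
\item sites $(\chi_T,B_T)$ of scale $H$, valid for $X$, with disjoint supports and total cost at most $\kappa g/b$;
\item functions $\theta_j:V\to[0,1]$ with disjoint supports, each of mass at most $m$, and with $\sum_j\cp_H(\theta_j)\le\kappa g/b$.
\end{enumerate}
Moreover, the vertices at which some $\chi_T$ and some $\theta_j$ both equal $1$ have mass at least $\alpha g$.
\end{Thm}

We fix $X$ for the rest of this section, and write $u\in\mathcal F$ for a member of $\mathcal F(X)$.

\subsection{Cutting along Level Sets}

\begin{Lem}\label{hier}
There are successively finer partitions $\mathcal P_0=\{V\},\mathcal P_1,\dots,\mathcal P_I$ with the following data. Each $T\in\mathcal P_i$ has a function $\psi_T:V\to[0,1]$ supported in $T$, and for each $u\in\mathcal F$ a closed interval $J_T(u)$ of length $H_i$. The interval depends continuously on $u$ and shifts with it under addition of constants. Furthermore:
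\begin{enumerate}
\item[(a)] At level $0$ we have $\psi_V=1$ and $u(V)\subseteq J_V(u)$. If $T'\in\mathcal P_i$ lies in $T\in\mathcal P_{i-1}$, then $\psi_{T'}\le\psi_T$ and $J_{T'}(u)\subseteq J_T(u)$.
\item[(b)] The vertices of $T$ where $u$ is above $J_T(u)$ have mass less than $m$, and so do those where $u$ is below it.
\item[(c)] At each level, the set where $\sum_T\psi_T<1$ has mass at most $\mu(V)/(4I)$.
\item[(d)] At each level, $\sum_T\cp_{H_i}(\psi_T)\lesssim g/b$.
\end{enumerate}
\end{Lem}

\begin{proof}
Every part will have mass at least $m$, so there will be at most $g/m$ splits. For a part $T$, let $q^+_T(u)$ be the largest $c$ with $\mu(T\cap\{u\ge c\})\ge m$, and let $q^-_T(u)$ be the smallest $c$ with $\mu(T\cap\{u\le c\})\ge m$. Put $\epsilon=1/(4I\log_2g)$, and choose an even $N\lesssim1$ with $(1+\epsilon)^{N/2-1}>g$.

To pass from $\mathcal P_{i-1}$ to $\mathcal P_i$, repeat the following as long as some part $T$ and some $u\in\mathcal F$ have $q^+_T(u)-q_T^-(u)>H_i$. Divide the range between these two numbers into $N$ equal intervals. For one of them, say $(c-h,c+h)$, the mass of $T$ with values inside it is at most $\epsilon$ times the smaller of the masses on its two sides. Otherwise the mass on one side would grow by a factor $1+\epsilon$ at each of $N/2-1$ steps. Split $T$ into $T\cap\{u<c\}$ and $T\cap\{u\ge c\}$.

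For this split $a$, write $(u_a,z_a)$ for the pair used, and let $\varphi_a$ be $(u_a-c)/h$ truncated to $[-1,1]$. On a part $T$, let $\psi_T$ be the minimum of $1$ and the $|\varphi_a|$ over the splits leading to $T$. A vertex is on the lighter side of at most $\log_2g$ splits, so (c) holds.

Let $\max J_V(u)=\max u$. For $T'\subseteq T$ as in (a), let
$$\max J_{T'}(u)=\min\big(\max J_T(u),\ q^-_{T'}(u)+H_i\big).$$
Then (a) and (b) follow by induction, because $q^+_{T'}-q^-_{T'}\le H_i$, and because (b) for $T$ gives $q^+_{T'}\le\max J_T$ and $q^-_{T'}\ge\min J_T$.

For (d), fix a level $i$ and put $\Delta_e=\sum_T|d\psi_T(e)|$. Given $0<\tau<1$, rerun the splits made so far, but divide in three according as $\varphi_a<-\tau$, $|\varphi_a|\le\tau$ or $\varphi_a>\tau$, and never divide a middle set again. The sets $\{\psi_T>\tau\}$ are among the resulting pieces. Number the pieces consistently with the order low, middle, high at every split, and let $f$ be the numbering.

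An edge with $df\ne0$ crosses one of the two levels of $u_a$ at the first split $a$ that separates its ends, and $du_a$ has the sign of $df$. By (\ref{flux}), each split accounts for at most $8s$ downhill edges outside $X$ and at most $8sb$ links. So $f$ has at most $9g/b^3$ downhill edges, and at most $8g/b^2$ links have $df\neq 0$. By Proposition \ref{orient}(c), $\lesssim g/b$ edges have $df\ne0$. Integrating over $\tau$ gives $\sum_e\Delta_e\lesssim g/b$.

If $\Delta_e>0$, then $\Delta_e\le|d\varphi_a(e)|$ for some split $a$. This holds whether the ends of $e$ lie in one part or are separated by $a$. Every split so far has $h\ge H_i/(2N)$, so
$$H_i\Delta_e^2/\ell_e\le2N\Delta_e|du_a|/\ell_e\le2N\big(\Delta_e+|z_a|\,|d\varphi_a|\big).$$
Finally $\sum_e|z_a|\,|d\varphi_a|=\sum_v\varphi_a\dv z_a\le8s$ for each of the at most $g/m$ splits.
\end{proof}

\subsection{Envelopes}

Lemma \ref{hier} controls each $u$ outside a set of small mass, but that set depends on $u$. To control all $u$ at once we take their maximum. Given a finite list $\mathcal U$ of members of $\mathcal F$ and real numbers $\xi_u$, define for every part $T$ at every level the function
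\begin{equation}\label{env}
w_T=\max\Big(0,\ \max_{u\in\mathcal U}\big(u-\max J_T(u)+\xi_u\big)\Big)
\end{equation}
on $V$. By Lemma \ref{hier}(a), $|w_{T'}-w_T|\le H_i$ when $T'\in\mathcal P_i$ lies in $T\in\mathcal P_{i-1}$.

\begin{Lem}\label{energy}
Fix a level $i$, let $H=H_i$, and put $f_T=\big(8H(2\psi_T-1)_+-w_T\big)_+$. Then
$$\sum_{T\in\mathcal P_i}\sum_e|df_T|\big(1+|dw_T|/\ell_e\big)\lesssim Hg/b,\qquad
\sum_{T\in\mathcal P_i}\cp_H(f_T/H)\lesssim g/b .$$
The same holds with $\min J_T(u)-u$ in place of $u-\max J_T(u)$ in \eqref{env}.
\end{Lem}

\begin{proof}
The last assertion follows from the first by reversing every edge and negating every $u$. This preserves $du$ and $z$, negates $\dv z$, and preserves Proposition \ref{orient}(b).

\smallskip\noindent\emph{A flow for $w=w_T$.}
Since $0\in\mathcal F$, the function $w$ is the maximum of a finite list of members of $\mathcal F$. At each vertex choose the first one attaining the maximum. If $(u_1,z_1)$ is chosen at the tail of an edge and $(u_2,z_2)$ at its head, then $du_2\le dw\le du_1$, and either the two choices coincide or $du_2<du_1$. Off $X$ we can therefore choose $z_T$ so that $(w,z_T)$ obeys $\zeta_e$ and $z_2\le z_T\le z_1$. On $X$ we put $z_T=dw/\ell$, which lies in $[z_2-1,z_1+1]$. Consequently
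$$\dv z_T\le\beta:=P+3\deg/b+\deg_X,$$
where $\deg_X$ counts incident edges of $X$. The total of $\beta$ is $\lesssim g/b$. All the pairs $(w_T,z_T)$ are passive and obey the same laws. Let $\sigma_T=\beta-\dv z_T\ge0$, and write $\sigma_T(f)=\sum_v\sigma_Tf$.

\smallskip\noindent\emph{The sinks are small.}
Put $K_j=\sum_{T\in\mathcal P_j}\sigma_T\big((\psi_T-\frac j{2I})_+\big)$. Then $K_0$ is the total of $\beta$. For $T'\in\mathcal P_j$ inside $T\in\mathcal P_{j-1}$, let $v=w_{T'}-w_T$ and
$$\eta=\Big(\psi_{T'}-\frac{j-1}{2I}+\frac{v-H_j}{4IH_j}\Big)_+,\qquad\text{so that}\qquad
\Big(\psi_{T'}-\frac j{2I}\Big)_+\le\eta\le\Big(\psi_{T'}-\frac{j-1}{2I}\Big)_+ .$$
We have $\sigma_{T'}(\eta)-\sigma_T(\eta)=-\sum_e(z_{T'}-z_T)\,d\eta$. On each edge, $d\eta$ is a multiple of $d\psi_{T'}+dv/(4IH_j)$ by a factor in $[0,1]$. Also $(z_{T'}-z_T)\,dv\ge0$ and $|z_{T'}-z_T|\le2+|dv|/\ell$. So an edge contributes positively only if $|dv|<4IH_j|d\psi_{T'}|$, and then it contributes at most $|d\psi_{T'}|\,(2+4IH_j|d\psi_{T'}|/\ell)$.

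The functions $\psi_{T'}$ with $T'\subseteq T$ have disjoint supports and are at most $\psi_T$. Summing over all $T'$ gives
$$K_j\le K_{j-1}+4I\sum_{T'}\cp_{H_j}(\psi_{T'}).$$
By Lemma \ref{hier}(d), $K_i\lesssim g/b$.

\smallskip\noindent\emph{The energy is small.}
Drop the index $T$, and put $y=-df$ and $\delta=8H\,d(2\psi-1)_+$. On each edge, $y$ is a multiple of $dw-\delta$ by a factor in $[0,1]$. All sums below are also taken over $T\in\mathcal P_i$. Since $f\le16H(\psi-\frac12)_+$,
$$\sum_ezy=-\sum_vf\dv z\le\sum_T\sigma(f)\le16HK_i\lesssim Hg/b .$$
On edges with $|dw|\le2|\delta|$ we have $|y|\le3|\delta|$ and $|z|\le1+2|\delta|/\ell$. By Lemma \ref{hier}(d), the sum of $|y|(1+|z|)$ over these edges is $\lesssim Hg/b$. On every other edge $y\,dw\ge0$, so $zy=|z||y|$. Hence $\sum|z||y|\lesssim Hg/b$ over all edges.

On an edge of the second kind outside $X$, the inequality $y>0$ forces $z\ge1$. An edge of $X$ has $|y|\le8H$ and meets at most two parts. So $\sum y_+\lesssim Hg/b$, and Proposition \ref{orient}(b) gives $\sum|y|\lesssim Hg/b$. The lemma now follows from $|dw|/\ell\le|z|+1$ and $y^2\le2|y||dw|+\delta^2$.
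\end{proof}

\subsection{Proof of Theorem \ref{regions}}

Let $w_T^+$ be the function (\ref{env}) formed from all of $\mathcal F$ with $\xi=0$, and let $w^-_T$ be its counterpart formed from $\min J_T(u)-u$. By compactness, finite lists give the same functions, so Lemma \ref{energy} applies to both. Call a vertex $x\in T\in\mathcal P_i$ \emph{regular at level $i$} if $w_T^\pm(x)\le H_i$. Every vertex is regular at level $0$. Using Lemma \ref{hier}(c), one of the following holds.

\begin{enumerate}
\item[(A)] For $i=I$, there is a set $Y$ of mass at least $\mu(V)/4$ whose vertices are regular at level $i$ and have $\psi_T=1$.
\item[(B)] For some $i\ge1$ and some sign $\pm$, there is a set $Y$ of mass at least $\mu(V)/(8I)$ whose vertices are regular at level $i-1$, and at level $i$ have $\psi_T=1$ and $w_T^\pm>H_i$.
\end{enumerate}
Fix this $i$ and put $H=H_i$. In both cases $w^+_T,w^-_T\le3H$ on $Y\cap T$.

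\smallskip\noindent\emph{The sites.}
With $f_T^\pm$ as in Lemma \ref{energy}, set
$$\chi_T=\min(1,\ f_T^+/H,\ f_T^-/H),\qquad B_T=\lceil(w_T^+-8H)_+\rceil .$$
Then $\chi_T=1$ on $Y\cap T$. The support of $\chi_T$ lies in $T$, and $w_T^\pm<8H$ there. So these are sites, and they are valid, with $\rho=\max J_T(u)$. On an edge where $d\chi_T$ and $dB_T$ are both nonzero, $f_T^+$ vanishes at one end, and we have $|d\chi_T|\le|df_T^+|/H$ and $|dB_T|\le|dw_T^+|+1$. By Lemma \ref{energy} the total cost is $\lesssim g/b$.

\smallskip\noindent\emph{The functions $\theta_j$ in case \textup{(A)}.}
Take a witness $u$ for $t=0$. By (\ref{flux}) and Proposition \ref{orient}(b), every set $\{u>c\}$ has at most $72s$ boundary edges. In particular each vertex has degree, and hence mass, at most $144s\le m/2$. Order $V$ by $u$, and make at most $2g/m$ cuts to divide it into intervals of mass at most $m$. Let the $\theta_j$ be their indicator functions. As $H=\ell_{\min}$, their total capacity is $O(sg/m)$, and they cover all of $V$.

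\smallskip\noindent\emph{The functions $\theta_j$ in case \textup{(B)}.}
By symmetry suppose the sign is $+$. For each $x\in Y\cap T$ choose $u\in\mathcal F$ with $u(x)-\max J_T(u)>H$. This gives a list $\mathcal U$ of at most $3g$ functions. Let the variables $\xi_u+H/2$ be independent and exponential with mean $\tau=H/(2\ln(30g))$. With probability at least $9/10$, every $\xi_u$ lies in $[-H/2,0]$.

By \cite[Lemma 4.4 and its proof]{MPX}, if independent exponential variables of mean $\tau$ are added to arbitrary real numbers, then the two largest sums are within $c$ of each other with probability at most $c/\tau$. So we can fix all $\xi_u\in[-H/2,0]$ such that the following holds on a set $Y'\subseteq Y$ with $\mu(Y')\ge\mu(Y)/2$. The largest of the numbers $u(x)-\max J_T(u)+\xi_u$ exceeds all the others by at least $\tau/10$. This largest number lies in $[H/2,3H]$.

Label the members of $\mathcal U$ by distinct binary words of a common length $O(\log g)$, and let $u[l]$ be the $l$th digit of $u$. Let $w_T^{l,c}$ and $f_T^{l,c}$ be the functions of Lemma \ref{energy} for the sublist with $u[l]=c$. Define $\theta_{T,u}$ to be
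$$\frac{10}{\tau}\min_l\big(f_T^{l,1-u[l]}-f_T^{l,u[l]}\big)$$
truncated to $[0,1]$. Every vertex of $Y'$ has $\theta_{T,u}=1$ for some pair $(T,u)$.

If $\theta_{T,u}(x)>0$, then $x\in T$ and $w_T^{l,u[l]}(x)>w_T^{l,1-u[l]}(x)\ge0$ for all $l$. So $u$ is the unique maximizer at $x$, and $u(x)>\max J_T(u)$. The supports are therefore disjoint, and they have mass less than $m$ by Lemma \ref{hier}(b). Each edge meets at most two supports, and $|d\theta_{T,u}|\lesssim\max_{l,c}|df_T^{l,c}|/H$. Lemma \ref{energy}, applied to the $O(\log g)$ sublists, shows that the total capacity is $\lesssim g/b$.

In both cases the required set has mass at least $\mu(V)/(16I)\gtrsim g$. \qed

\section{Assembling the Traps}

The sites of Theorem \ref{regions} depend on $X$, while $X$ must contain the edges altered by the traps. To break this circle we first fix a supply of regions that does not depend on $X$.

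Call a family of functions as in part (2) of Theorem \ref{regions} a \emph{packing} of scale $H$. Its \emph{core} is the set where one of them equals $1$. At each of the $I+1$ scales, keep choosing packings whose core adds mass at least $\alpha g/2$ to the cores already chosen at that scale, until none is left. Altogether we choose $N_0\lesssim1$ packings. In each of them, add functions together to obtain at most $2g/m$ functions, whose supports have mass at most $2m$. This at most doubles the total capacity. We call the resulting functions \emph{containers}, and each has the scale of its packing.

A container is \emph{good for} $X$ if its support contains the disjoint supports of some sites of its scale that are valid for $X$ and have total value at least $b^2s$. It is then good for every subset of $X$.

\begin{Lem}\label{good}
If $|X|\le g/b^3$, then $\gtrsim g/m$ containers are good for $X$.
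\end{Lem}

\begin{proof}
Apply Theorem \ref{regions}. For each container $\theta$ of the resulting scale, the pairs $(\min(\theta,\chi_T),B_T)$ are sites valid for $X$. By the choice of packings, the sets where these functions equal $1$ have total mass at least $\alpha g/2$. Within one packing each edge meets at most two of their supports, and $\sum_\theta\min(\theta,\chi_T)\le\chi_T$. So their total cost is $\lesssim g/b$, and their total value is at least $\alpha g/4$. Containers that are not good account for at most $(2N_0g/m)b^2s=2N_0g/b\le\alpha g/8$ of this, and each good container accounts for at most $2m$.
\end{proof}

For a set $\mathcal W$ of containers, let $X(\mathcal W)$ consist of the edges of those cycles of $\mathcal C$ that lie in the support of a member of $\mathcal W$.

\begin{Lem}\label{loo}
There is a set $\mathcal W$ of at least $4bk$ containers, with disjoint supports, such that each $\theta\in\mathcal W$ is good for $X(\mathcal W\setminus\{\theta\})$.
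\end{Lem}

\begin{proof}
Put each container in a set $\mathcal R$ independently with probability $p=1/(8N_0b^3)$. The expected size of $X(\mathcal R)$ is at most $g/(2b^3)$, so Lemma \ref{good} applies to it with probability at least $1/2$. The event that $\theta$ is good for $X(\mathcal R\setminus\{\theta\})$ is independent of the event $\theta\in\mathcal R$, and it occurs whenever $\theta$ is good for $X(\mathcal R)$. Hence the expected number of $\theta\in\mathcal R$ that are good for $X(\mathcal R\setminus\{\theta\})$ is
$$\gtrsim pg/m\gtrsim g/(b^6s)\ge b^2k,$$
by (\ref{hyp}). Take an outcome with this many, and keep those in the packing that contains most of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\mathcal W$ from Lemma \ref{loo}. In each $\theta\in\mathcal W$ take sites showing that it is good, and apply Theorem \ref{trap} to each site. Call the resulting cycles the active cycles of $\theta$. Let $t$ have the prescribed values on all active cycles and vanish elsewhere. We claim that $t$ has no witness. By Lemma \ref{wit}, $D_t-P$ is then the required divisor.

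Suppose that $u$ is a witness, and let $z=z^t(u)$. We use the laws $\zeta^t_e(y)=\zeta_e(y-t_e)$. Every pair obeying them is passive. If $(u_1,z_1)$ and $(u_2,z_2)$ obey the same laws on $\partial\Omega$, where $\Omega$ is a superlevel set of $u_1-u_2$, then monotonicity gives
\begin{equation}\label{comp}
\sum_\Omega\dv z_1\ge\sum_\Omega\dv z_2 .
\end{equation}
The pair $(u,\hat z)$ obeys the laws $\zeta^t$, where $\hat z$ is obtained from $z$ by putting $-1/b$ on the links where $z=0$. Proposition \ref{orient}(d) gives $\sum(\dv\hat z)_+\le3s$. Also $\dv\hat z\le\dv z+\deg/b$.

\smallskip\noindent\emph{Spreading the sources.}
Let $\omega=P+2\deg/b$, and let $\Phi_e$ be a primitive of $\zeta^t_e$. Minimize the convex function $\sum_e\Phi_e(du')-\sum_v\omega u'$ over all $u'\le u$. The optimality conditions give a flow $z'$ such that $(u',z')$ obeys $\zeta^t$ and $\dv z'\le\omega$, with equality on $W=\{u'<u\}$. By (\ref{comp}),
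$$P(W)+\frac{2\vol W}{b}=\sum_W\dv z'\le\sum_W\dv\hat z\le P(W)+k+\frac{\vol W}{b}.$$
Hence $\vol W\le bk$.

The set $\{\dv z'>0\}$ contains $W$, so $u'=u$ outside it. Since $u'\le u$ and the laws are continuous at $du$, the flow $z'$ sends no more out of this set along any edge than $\hat z$ does. Therefore $\sum(\dv z')_+\le3s$.

Discard from consideration every container whose support contains $v_0$, a vertex of $W$, or a neighbor of one. At most $2bk+1$ are discarded, so at least $k$ remain. Let $\theta$ be one of them.

\smallskip\noindent\emph{Removing the traps in $\theta$.}
Let $U$ be the set of vertices on the active cycles of $\theta$, so that $\vol U\ge b^2s$. Define $\gamma=(\dv z')_++1/(b|V|)$ off $U$. On $U$, let $\gamma$ be the negative multiple of the degree for which $\sum_V\gamma=0$. Then $\|\gamma\|_1\le8s$ and $|\gamma|\le P+3\deg/b$.

Reset $t$ to zero on the active cycles of $\theta$ only. Convex minimization, now without constraints, gives a pair $(u'',z'')$ that obeys the resulting laws and has $\dv z''=\gamma$. By construction
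$$(u'',z'')\in\mathcal F\big(X(\mathcal W\setminus\{\theta\})\big).$$

Add a constant to $u''$ so that $\max(u'-u'')=0$, and let $\Omega$ be the set where this maximum is attained. If $\Omega$ missed $U$, the two pairs would obey the same laws on $\partial\Omega$, and (\ref{comp}) would contradict the fact that $\dv z'<\gamma$ off $U$. So $u'(x_0)=u''(x_0)$ for some $x_0\in U$.

This vertex is on an active cycle of a site $(\chi,B)$ in $\theta$, and that site is valid for $X(\mathcal W\setminus\{\theta\})$. On $\supp\chi$ and its neighbors we have $u=u'$. Hence, for some $\rho$,
$$u=u'\le u''\le\rho+8H+B\ \text{ there},\qquad u(x_0)=u''(x_0)\ge\rho-9H .$$
Thus $u$ is controlled at $x_0$, and Theorem \ref{trap} gives a vertex of $\supp\theta$ with $\dv z\ge1$.

We have found $k$ distinct vertices other than $v_0$ with $\dv z\ge1$. This contradicts the definition of a witness.
\end{proof}

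Corollary \ref{half} is the case $d=g-1$, in which $(r+1)(g-d+r)=(r+1)^2$.

\section{Remaining Questions}

The thread lengths entered the bounds only through the number $I$ of scales. When the lengths grow geometrically along the graph, a trap of the kind we need must span many scales at once, and our sites do not allow this.

\begin{Ques}
Can $\lambda$ be replaced by $\log g$ in Theorem \ref{main}, or even by a constant?
\end{Ques}

Our construction also uses envelopes over all of $\mathcal F(X)$ and a maximal choice of packings, so it does not give an efficient algorithm.

\begin{Ques}
Can a divisor as in Theorem \ref{main} be found in time polynomial in the size of $G$?
\end{Ques}

For wheel graphs, the likeness between critical groups and Jacobians was seen in their orders and group structures. Theorem \ref{main} shows that for every graph it extends to special divisors, in all ranks and to within a power of the logarithm of the size. Whether the classical bound holds exactly remains open.

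\end{document}
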